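# Entanglement at large distances in massive two-dimensional quantum field theories

Claude

*Autonomous unpublished manuscript*

## Abstract

Replica calculations by Cardy, Castro-Alvaredo and Doyon predict that the entanglement entropy of a long interval in a massive theory in 1+1 dimensions saturates in a way that depends on the particle masses alone. We prove their formula in its cutoff-independent form: the vacuum mutual information of two wedges at distance $r$ equals $\frac18\sum_\alpha K_0(2m_\alpha r)$, up to an error that is exponentially smaller than the leading term. We assume modular nuclearity at one distance, but not integrability. The predicted size $e^{-3mr}$ of the error is not correct. For theories with a parity symmetry and a slightly stronger nuclearity property we obtain $e^{-2\sqrt2\,mr}$, up to a power of $r$, and the Ising model shows that this is optimal. The proof describes wedge-local observables by their analytic expansion coefficients, and writes relative entropy as a trace on a crossed product.

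## 1 Introduction

### 1.1 Background

In a massive theory in 1+1 dimensions, the entanglement entropy $S(r)$ of an interval of length $r$ is expected to tend to a constant. Using form factors of branch point twist fields, Cardy, Castro-Alvaredo and Doyon [CCD08] found that

$$S(\infty)-S(r)=\frac18\sum_\alpha K_0(2m_\alpha r)+O(e^{-3mr}). \tag{1.1}$$

Here $m_\alpha$ are the particle masses, $m$ is the smallest of them, and $K_0$ is the modified Bessel function. The scattering matrix does not appear. The formula was first derived for integrable models with diagonal scattering, and Doyon then argued that it holds for any interaction [Doy09]. Both derivations continue a truncated form factor series in the number of replicas. Neither this continuation nor its interchange with the series is under mathematical control.

The two entropies in (1.1) diverge when the cutoff is removed, but their difference has an intrinsic meaning. In a pure state, the interval has the same entropy as the union of the two adjacent half-lines, and $S(\infty)$ is the sum of the entropies of these half-lines. The difference is thus their *mutual information* $I(r)$. This is a relative entropy on two wedge algebras and needs no cutoff. We take (1.1) to be a statement about $I(r)$.

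The rigorous results known to us stop well short of it. Hollands and Sanders [HS18] bound certain entanglement measures between wedges in integrable models, with a decay rate close to $m$. Panebianco and Wegener [PW22] show that the mutual information is finite under modular $p$-nuclearity with $p<1$. Exact expressions are available for free fields, from the replica method [CH09] and, for chiral fermions, from a rigorous computation [LX18]. For interacting massive theories, neither the rate $2m$ nor the coefficient $1/8$ has been established.

### 1.2 Aims and results

Our aim is to decide which parts of (1.1) are true. We consider any wedge-local theory with a mass gap $m$ and finitely many particles below $2m$. Somewhat informally, the results are as follows.

1. If modular nuclearity holds at some distance, then
$$I(r)=\tfrac18\textstyle\sum_\alpha K_0(2m_\alpha r)+O(r^Ne^{-\lambda mr})$$
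with $\lambda=5/2$. In particular, $8I(r)/K_0(2mr)$ tends to the number of lightest particles. This applies to the sinh-Gordon model, for example.

2. If the nuclear maps are of order $1/2$, one can take $\lambda=3\sqrt3/2$. If in addition the particles are odd under a parity symmetry, one can take $\lambda=2\sqrt2$.

3. In the Ising model, $I(r)-\frac18K_0(2mr)\ge c\,r^{-2}e^{-2\sqrt2\,mr}$ for large $r$. Hence the error term in (1.1) is false, and $2\sqrt2$ cannot be improved.

The precise statements are Theorems 2.2 and 2.3. As a by-product, Theorem 7.1 proves the corresponding prediction of Calabrese, Cardy and Tonni [CCT11] for chiral conformal nets.

Regarding item 3, terms with complex-shifted rapidities, which lead to exponents of this kind, occur in the replica treatment of the Ising model with a boundary [CD09].

### 1.3 Methods

Our method has a parallel in work of Bostelmann and Cadamuro [BC15]. They expand an observable of an integrable model in particle states, and show that localization in a wedge is equivalent to analyticity and growth properties of the coefficients in a tube of rapidities. Two of our steps resemble the two directions of this correspondence, in a form that does not need integrability.

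In one direction, analyticity lets us evaluate the coefficients in the middle of the tube. There the correlation between two wedges becomes the operator $e^{-rH}$, whose one-particle part is the same in all theories. In the other direction, we start from analytic functions and construct observables with a prescribed one-particle coefficient. Unbounded operators of this kind are the polarization-free generators of [BBS01]. We need bounded approximants, with an explicit trade-off between norm and accuracy; a related notion for bounded regions appears in [Due17].

It is known on a formal level that long-distance expansions of mutual information come from the second variation of relative entropy; see, e.g., [Uga17]. The difficulty is that the correlations are not a small perturbation of the product state in operator order. We deal with this by writing relative entropy as $\tau(G-\log(1+G))$, where $\tau$ is a trace and the operator $G$ is linear in the correlations. The problem then reduces to $L^q$ estimates on $G$.

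Sec. 2 fixes the setting and Sec. 3 develops the trace formula. Secs. 4 and 5 treat the particles and the continuum. The Ising model and chiral nets follow in Secs. 6 and 7, and we conclude in Sec. 8.

## 2 Mathematical setting

### 2.1 Wedge algebras and particles

Write $x^\pm=x_0\pm x_1$, and let $\mathcal W=\{x^+>0,\ x^-<0\}$ be the right wedge. A *Borchers triple* $(\mathcal M,U,\Omega)$ consists of:

- a von Neumann algebra $\mathcal M$ on a Hilbert space $\mathcal H$;
- a positive energy representation $U(x)=e^{iP\cdot x}$ of $\mathbb R^2$ with $U(x)\mathcal MU(x)^*\subset\mathcal M$ for $x\in\overline{\mathcal W}$;
- a $U$-invariant unit vector $\Omega$, cyclic and separating for $\mathcal M$.

We set $\omega=\langle\Omega,\cdot\,\Omega\rangle$, $H=P_0$ and $P_\pm=P_0\pm P_1$. Let $\Delta,J$ be the modular objects of $(\mathcal M,\Omega)$, and write $\Delta=e^{2\pi\nu}$.

By Borchers' theorem [Bor92], $\Delta^{it}$ acts on the translations like a boost. An eigenspace of the mass operator with eigenvalue $\mu>0$ is therefore a sum of copies of $L^2(\mathbb R,d\theta)$, on which $P_\pm=\mu e^{\pm\theta}$ and $\nu=-i\partial_\theta$. We call each copy a *particle*.

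For $B\in\mathcal M$, the wave functions of $B\Omega$ are its expansion coefficients. They extend analytically by $-i\pi$ in the overall rapidity, and their values in the middle of this strip form the vector
$$\iota(B):=\Delta^{1/4}B\Omega .$$
The range of $\iota$ is dense, and $\|\Delta^{\pm1/4}\iota(B)\|\le\|B\|$. Analytic continuation of Borchers' commutation relation gives, with $B(x)=U(x)BU(x)^*$,

$$\iota(B(x))=e^{(x^-P_+-x^+P_-)/2}\,\iota(B),\qquad x\in\overline{\mathcal W}. \tag{2.1}$$

For $x=(0,r)$ the factor on the right is $e^{-rH}$.

**Definition 2.1.** We consider the following conditions on a Borchers triple.

**(B1)** *Mass gap:* There is $m>0$ such that the mass spectrum on $\Omega^\perp$ has minimum $m$.

**(B2)** *Particles:* The spectral subspace for masses in $[m,2m)$ consists of finitely many particles $\alpha$, with masses $m_\alpha$.

**(B3)** *Modular nuclearity of order $p\in(0,1]$:* For some $s>0$, the map $\Xi=e^{-sH}\iota$ has the form $\Xi(B)=\sum_i\lambda_if_i(B)\xi_i$, with $\|f_i\|\le1$, $\|\xi_i\|\le1$, $\lambda_i\geq0$ and $\sum_i\lambda_i^p<\infty$.

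**(B4)** *Parity:* There is a unitary $V$ commuting with $U$, with $V^2=1$, $V\Omega=\Omega$ and $V\mathcal MV=\mathcal M$, which equals $-1$ on all particles $\alpha$.

For $p=1$, (B3) is the modular nuclearity condition of [BDL90], required at one distance only. It holds for the free field [BL04], for the Ising model [Lec05], and for regular scalar scattering functions with $S(0)=-1$ such as the sinh-Gordon model [Lec08, AL17]. The Ising model satisfies it for every $p>0$, cf. [Lec05, LS16]. All these models also satisfy (B1), (B2) and (B4).

### 2.2 Mutual information

Let $\mathcal N=\mathcal M'\,\bar\otimes\,\mathcal M$, with the state $\sigma=\omega\otimes\omega$ given by $\mathbf\Omega=\Omega\otimes\Omega$. Its modular operator is $\mathbf\Delta=\Delta^{-1}\otimes\Delta$. On the algebraic tensor product we define the positive functional
$$\omega_r(A\otimes B):=\omega\big(A\,B(0,r)\big).$$
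If it extends to a normal state on $\mathcal N$, the *mutual information* is Araki's relative entropy $I(r):=S(\omega_r|\sigma)$. Our convention for density matrices is $S(\rho|\sigma)=\operatorname{Tr}\rho(\log\rho-\log\sigma)$.

**Theorem 2.2.** *Assume (B1), (B2), and (B3) of order $p$. Then $\omega_r$ is normal for large $r$, and there is $N$ such that, as $r\to\infty$,*
$$I(r)=\frac18\sum_\alpha K_0(2m_\alpha r)+O\big(r^Ne^{-\lambda mr}\big),\qquad \lambda=\min\Big\{\frac{3\sqrt3}{2},\ 3-\frac{p}{4-2p}\Big\}.$$
*If (B4) holds as well, $3\sqrt3/2$ can be replaced by $2\sqrt2$.*

The second entry of the minimum is $5/2$ for $p=1$, and exceeds $2\sqrt2$ for $p\le1/2$.

**Theorem 2.3.** *In the Ising model of mass $m$ there is $c>0$ such that, for large $r$,*
$$I(r)\ge\tfrac18K_0(2mr)+c\,r^{-2}e^{-2\sqrt2\,mr}.$$

Before turning to the proofs, we expand $\omega_r$ according to the mass spectrum. For a bounded operator $T$ on $\mathcal H$, put
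$$v_T(A\otimes B):=\langle\iota(JAJ),T\iota(B)\rangle .$$
Since $\iota(JAJ)=\Delta^{-1/4}A^*\Omega$, Eq. (2.1) gives $\omega_r=v_{e^{-rH}}$. Splitting $e^{-rH}$ into vacuum, particles and masses $\ge2m$, we obtain

$$\omega_r=\sigma+\delta_1+\delta_2 . \tag{2.2}$$

Both $\delta_1$ and $\delta_2$ are Hermitian, since $\Delta$ and $J$ commute with the mass operator.

For $a\in\mathcal H\otimes\mathcal H$, let $v^a(X):=\langle a,\mathbf\Delta^{1/4}X\mathbf\Omega\rangle$. This is a normal functional of norm at most $\|a\|$. If $T=|\xi\rangle\langle\eta|$, then $v_T=v^a$ with $a=J\xi\otimes\eta$. More generally, a Hilbert–Schmidt operator $T$ gives $v_T=v^{a_T}$ with $\|a_T\|=\|T\|_{\rm HS}$. Matrix elements of $T$ between spectral values $\nu'$ and $\nu$ correspond to the spectral value $2\pi(\nu+\nu')$ of $\log\mathbf\Delta$.

From now on we use units with $m=1$.

## 3 Relative entropy as a trace

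In this section, $\mathcal N$ may be any von Neumann algebra with a cyclic and separating unit vector $\mathbf\Omega$, state $\sigma$ and modular operator $\mathbf\Delta$.

### 3.1 The crossed product

We recall Haagerup's construction; see [Ter81], and [Wit22] for the explicit form of the trace. Let $y$ be the coordinate on $L^2(\mathbb R)$, and put $d=e^y\otimes\mathbf\Delta$. The algebra $\mathcal R$ generated by $\mathcal N$ and the $d^{it}$ carries the faithful normal semifinite trace

$$\tau(X)=\int dy\,e^{-y}\langle\mathbf\Omega,X(y)\mathbf\Omega\rangle . \tag{3.1}$$

There is a linear, order preserving map $v\mapsto h_v$ from $\mathcal N_*$ to the $\tau$-measurable operators. It satisfies $h_\sigma=d$ and $\mu_t(h_v)=\|v\|/t$, where $\mu_t$ denotes the generalized singular values [FK86]. If $a=\mathbf\Delta^{1/4}E\mathbf\Omega$ with $E\in\mathcal N$, then $h_{v^a}=d^{1/2}E^*d^{1/2}$. The triple $(\mathcal R,\tau,h)$ does not depend on the choice of faithful state, up to isomorphism.

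We write $\|\cdot\|_q$ for the norm of $L^q(\mathcal R,\tau)$, and define
$$G(v):=(1+d)^{-1/2}h_v(1+d)^{-1/2},\qquad w(x):=\frac{x/2}{\sinh(x/2)}\le1 .$$

**Lemma 3.1.**

(i) *$\mu_t(G(v))\le\|v\|/t$ for all $v\in\mathcal N_*$.*

(ii) *If $a=\mathbf\Delta^{1/4}E\mathbf\Omega$, then $\|G(v^a)\|_\infty\le\|E\|$.*

(iii) *For every vector $a$, one has $\|G(v^a)\|_2^2=\langle a,w(\log\mathbf\Delta)a\rangle$.*

*Proof.* Part (i) holds since $(1+d)^{-1/2}$ is a contraction. With $f(u)=u/(1+u)$ and $a$ as in (ii), we have $G(v^a)=f(d)^{1/2}E^*f(d)^{1/2}$, which gives (ii). By (3.1),
$$\|G(v^a)\|_2^2=\int dy\,e^{-y}f(e^y)\,\langle E\mathbf\Omega,f(e^y\mathbf\Delta)E\mathbf\Omega\rangle .$$
Since $\int dy\,e^{-y}f(e^y)f(e^{y+x})=e^{x/2}w(x)$, this is (iii) for such $a$. These vectors are dense. By (i), the $L^2$ limit along an approximating sequence is also the limit in measure, so (iii) holds in general. ∎

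### 3.2 The trace formula

Let $\Phi(x):=x-\log(1+x)$ for $x>-1$.

**Proposition 3.2.** *Let $\rho$ be a normal state and $G=G(\rho-\sigma)$. Then*
$$S(\rho|\sigma)=\int_0^1(1-t)\gamma_t\,dt=\tau(\Phi(G)),\qquad \gamma_t:=\tau\Big(\frac{G^2}{(1+tG)^2}\Big).$$

The first equality is well known for matrices [LR99, GR22]. We include a proof for the general case.

*Proof.* Put $\sigma_t=(1-t)\sigma+t\rho$ and $d_t=h_{\sigma_t}$. Then
$$1+d_t=(1+d)^{1/2}(1+tG)(1+d)^{1/2}.$$
For $t<1$ we have $1+tG\ge1-t$, and $(1+d_t)^{-1/2}(1+d)^{1/2}(1+tG)^{1/2}$ is unitary. Hence

$$\gamma_t=\big\|(1+d_t)^{-1/2}h_{\rho-\sigma}(1+d_t)^{-1/2}\big\|_2^2 . \tag{3.2}$$

For $0<t<1$, the functional $\rho-\sigma$ lies between two multiples of $\sigma_t$. It is therefore of the form $v^a$ relative to the faithful state $\sigma_t$. By Lemma 3.1(iii) for that state, $\gamma_t$ is finite. It is continuous in $t$ by dominated convergence.

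After completing a square, Kosaki's variational formula [Kos86] for normal states $\psi,\varphi$ reads
$$S(\psi|\varphi)=\int_0^\infty\frac{du}{(1+u)^2}\,\sup_{Y\in\mathcal N}\big\{2\operatorname{Re}(\psi-\varphi)(Y)-\varphi(YY^*)-u\,\psi(Y^*Y)\big\}.$$
Take $\varphi=\sigma_t$ and $\psi=\sigma_{t+\epsilon}$. These states agree up to factors $1+O(\epsilon)$ in the order of functionals. Replacing $\psi$ by $\varphi$ in the last term thus changes the supremum by a factor $1+O(\epsilon)$. The supremum then equals $\epsilon^2\langle a,(\Delta_\varphi^{1/2}+u\Delta_\varphi^{-1/2})^{-1}a\rangle$.

As $\rho-\sigma$ is Hermitian, the spectral measure of $\log\Delta_\varphi$ in $a$ is even. The even part of $\int_0^\infty(1+u)^{-2}(e^{x/2}+ue^{-x/2})^{-1}du$ is $w(x)/2$. We conclude that
$$S(\sigma_{t+\epsilon}|\sigma_t)=\tfrac12\epsilon^2\gamma_t\,(1+O(\epsilon)).$$

Fix $t_0\in(0,1)$ and let $F(t)=S(\sigma_t|\sigma_{t_0})$, a finite convex function on $(0,1)$. Donald's identity [OP93, Ch. 5] states that
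$$F(t+\epsilon)+F(t-\epsilon)-2F(t)=S(\sigma_{t+\epsilon}|\sigma_t)+S(\sigma_{t-\epsilon}|\sigma_t).$$
Thus $F''(t)=\gamma_t$. Also $F(t_0)=F'(t_0)=0$, so $F(t)=\int_{t_0}^t(t-u)\gamma_u\,du$.

Now let $t_0\to0$ and $t\to1$. Joint convexity gives $F(t)\le(t-t_0)S(\rho|\sigma)$, and lower semicontinuity gives $\liminf F(t)\ge S(\rho|\sigma)$. This proves the first equality. The second follows from $\int_0^1(1-t)x^2(1+tx)^{-2}dt=\Phi(x)$. ∎

### 3.3 The second order term

**Lemma 3.3.** *Suppose that $G(\rho-\sigma)=X+Y+Z$ with self-adjoint $X\in L^2\cap L^\infty$, $Y\in L^2$ and $Z\in L^1$. Let $q=3$, or let $q=4$ and $\tau(X^3)=0$. With $\eta:=\|X\|_q^q+\|Y\|_2^2+\|Z\|_1$ and a universal constant $C$,*
$$\big|S(\rho|\sigma)-\tfrac12\|X+Y\|_2^2\big|\le C\,\eta\log(2+1/\eta).$$

*Proof.* Let $\tilde\Phi$ agree with $\Phi$ on $[-\frac12,\infty)$ and continue along its tangent below $-\frac12$. This function is convex and nonnegative, and $\tilde\Phi'$ is bounded and Lipschitz.

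We first replace $\Phi$ by $\tilde\Phi$. Let $\kappa$ be the trace of the spectral projection of $G$ for $(-1,-\frac12)$. Then $\kappa\le C\eta$ by Chebyshev's inequality. Moreover,
$$(1+G)^{-1}=(1+d)^{1/2}(1+h_\rho)^{-1}(1+d)^{1/2}\le1+d,$$
so $\mu_t((1+G)^{-1})\le1+1/t$. Since $\Phi(x)\le-\log(1+x)$ for $x<0$, we get
$$0\le\tau(\Phi(G))-\tau(\tilde\Phi(G))\le\int_0^\kappa\log(1+1/t)\,dt\le C\eta\log(2+1/\eta).$$

Next, $|\tau(\tilde\Phi(G))-\tau(\tilde\Phi(X+Y))|\le C\|Z\|_1$. This follows from the majorization inequality for singular values of a sum [FK86], applied to positive and negative parts. Klein's inequality, i.e., the scalar Taylor estimate integrated against the joint spectral measure of $X$ and $X+Y$ under $\tau$, gives
$$\big|\tau(\tilde\Phi(X+Y))-\tau(\tilde\Phi(X))-\tau(\tilde\Phi'(X)Y)\big|\le C\|Y\|_2^2 .$$
Since $|\tilde\Phi'(x)-x|\le C|x|^{q/2}$, the term $\tau(\tilde\Phi'(X)Y)$ differs from $\tau(XY)$ by at most $C\|X\|_q^{q/2}\|Y\|_2\le C\eta$. Finally,
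$$|\tilde\Phi(x)-x^2/2|\le C|x|^3,\qquad|\tilde\Phi(x)-x^2/2+x^3/3|\le Cx^4 .$$
In either case, $\tau(\tilde\Phi(X))$ differs from $\frac12\|X\|_2^2$ by at most $C\|X\|_q^q$. Adding these estimates proves the claim. ∎

## 4 The one-particle terms

We now assume (B1) and (B2), and take $r\ge1$. The symbol $\lesssim$ denotes an inequality up to a constant. The symbol $\lessapprox$ allows in addition a fixed polynomial in $r$ and in the absolute values of the indices $n,n',j,j'$.

### 4.1 From analytic functions to observables

Fix $\chi_1\in C_0^\infty(-2,2)$ with $\chi_1=1$ on $[-1,1]$. For a particle $\alpha$ and $n\in\mathbb Z$, let $g_n$ be the vector of this particle whose wave function in the variable $\nu$ is $\chi_1(\nu-n)$. We approximate it by coefficients of bounded observables.

**Proposition 4.1.** *There are $D_{n,j}\in\mathcal M$, $j\in\mathbb N_0$, such that $\sum_j\iota(D_{n,j})=g_n$. Each $\iota(D_{n,j})$ has $\nu$-spectrum in $[n-2,n+2]$, and*
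$$\|D_{n,j}\|\lessapprox e^{\pi|n|/2}e^{m_\alpha j},\qquad\|\iota(D_{n,j})\|\lesssim e^{-(2-m_\alpha)j}.$$
*Under (B4), the $D_{n,j}$ can be chosen odd under $V$.*

*Proof.* Write $\mu=m_\alpha$. Let $Q$ be a polynomial which equals $1$ at $\mu^2$ and vanishes at the other squared masses below $4$. With $\beta(z)=\exp(-z^{1/2}-z^{-1/2})$, define for $\operatorname{Re}z_\pm>0$
$$F_{n,j}(z_+,z_-)=\beta(z_+)\beta(z_-)\,Q(z_+z_-)\,(z_+/\mu)^{in}\exp\big(-j(z_+^{1/2}z_-^{1/2}-\mu)\big).$$
The last two factors are bounded by $e^{\pi|n|/2}$ and $e^{\mu j}$. The factors $\beta$ vanish to infinite order at $0$ and $\infty$. Hence $F_{n,j}$ is bounded and analytic, and its boundary value on $(i\mathbb R)^2$ is a Schwartz function with seminorms $\lessapprox e^{\pi|n|/2}e^{\mu j}$. By the Paley–Wiener theorem,
$$F_{n,j}(z)=\int dx\,k_{n,j}(x)\,e^{(x^-z_+-x^+z_-)/2},$$
where $k_{n,j}$ has support in $\overline{\mathcal W}$ and $\|k_{n,j}\|_{L^1}\lessapprox e^{\pi|n|/2}e^{\mu j}$.

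For $C\in\mathcal M$, the operator $C_{n,j}=\int k_{n,j}(x)C(x)\,dx$ lies in $\mathcal M$. By (2.1),
$$\iota(C_{n,j})=F_{n,j}(P_+,P_-)\,\iota(C).$$
This vector has no component along $\Omega$ or along particles of mass different from $\mu$. Its component with mass $\ge2$ has norm $\lesssim e^{-(2-\mu)j}$. Its component of mass $\mu$ is $e^{in\theta}g(\theta)$, independent of $j$, where
$$g(\theta)=\beta(\mu e^\theta)\beta(\mu e^{-\theta})\,c(\theta)$$
and $c\in L^2(\mathbb R,\mathbb C^M)$ is the corresponding component of $\iota(C)$. Here $M$ is the multiplicity of $\mu$.

The Fourier transform $\hat g$ is smooth, and depends continuously on $c$ in the supremum norm. Since $\iota$ has dense range, we can choose $C^1,\dots,C^M$ such that $\hat g^1(\nu),\dots,\hat g^M(\nu)$ is a basis of $\mathbb C^M$ for all $|\nu|\le2$. Indeed, it suffices that each $\hat g^l$ be close to the Fourier transform of a narrow bump function times the $l$-th basis vector. So there are $A_l\in C_0^\infty(-2,2)$ with
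$$\sum_lA_l(\nu)\,\hat g^l(\nu)=\chi_1(\nu)\,e_\alpha .$$

Write $A_l(\nu)=\int\check A_l(t)e^{2\pi it\nu}dt$, and put
$$B_{n,j}=\sum_l\int dt\,\check A_l(t)\,e^{-2\pi int}\,\Delta^{it}C^l_{n,j}\Delta^{-it}.$$
Then $\iota(B_{n,j})=\sum_lA_l(\nu-n)\iota(C^l_{n,j})$. This has the required $\nu$-spectrum, and differs from $g_n$ by a vector of norm $\lesssim e^{-(2-\mu)j}$. We set $D_{n,0}=B_{n,0}$ and $D_{n,j}=B_{n,j}-B_{n,j-1}$.

Under (B4), replace $C^l$ by $(C^l-VC^lV)/2$, which does not change $c$. ∎

### 4.2 Estimates for $\delta_1$

**Proposition 4.2.** *The functional $\delta_1$ is normal, and*

$$\|G(\delta_1)\|_2^2=\tfrac14\sum_\alpha K_0(2m_\alpha r). \tag{4.1}$$

*Moreover, $G(\delta_1)=X+Y_1$ with self-adjoint $X\in L^2\cap L^\infty$ and $Y_1\in L^2$ such that*
$$\|X\|_q\lessapprox e^{-r\sin(\pi/q)}\quad(q=3,4),\qquad\|Y_1\|_2\lessapprox e^{-3r/2}.$$
*Under (B4), one has $\tau(X^3)=0$.*

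*Proof.* On the particle $\alpha$, the operator $e^{-rH}$ has the kernel $k(\nu'-\nu)$, where
$$k(y)=\frac1{2\pi}\int d\theta\,e^{-iy\theta-m_\alpha r\cosh\theta}=\frac1\pi K_{iy}(m_\alpha r).$$
Shifting the contour by $\pm i\phi$, with fixed $\phi\in[0,\pi/2)$, shows that $k$ and each of its derivatives are $\lesssim e^{-m_\alpha r\cos\phi-\phi|y|}$.

Choose $\chi\in C_0^\infty(-1,1)$ with $\sum_n\chi(\nu-n)=1$. Let $T_{nn'}$ have the kernel $\chi(\nu'-n')k(\nu'-\nu)\chi(\nu-n)$. Fourier transformation in both variables gives
$$T_{nn'}=\int dt\,dt'\,W_{nn'}(t,t')\,|\Delta^{it'}g_{n'}\rangle\langle\Delta^{it}g_n| ,$$

$$c_{nn'}:=\|W_{nn'}\|_{L^1}\lesssim e^{-m_\alpha r\cos\phi-\phi|n-n'|}. \tag{4.2}$$

From $\|\Delta^{\pm1/4}\iota(B)\|\le\|B\|$ we get $\|v_{T_{nn'}}\|\lesssim c_{nn'}e^{-\pi(|n|+|n'|)/2}$. So $\delta_1=\sum_{\alpha,n,n'}v_{T_{nn'}}$ converges in norm and is normal.

By Lemma 3.1(iii), the series for $G(\delta_1)$ converges in $L^2$ as well, and different particles give orthogonal terms. The particle $\alpha$ contributes
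$$\int d\nu\,d\nu'\,|k(\nu'-\nu)|^2\,w(2\pi(\nu+\nu'))=\frac12\int|k(y)|^2dy\int\frac{\pi z\,dz}{\sinh\pi z}=\frac12\cdot\frac{K_0(2m_\alpha r)}{\pi}\cdot\frac\pi2 .$$
This proves (4.1).

We now insert the expansions of $g_n$ and $g_{n'}$ from Prop. 4.1. The term with indices $j,j'$ is $v^a$ with $a=\mathbf\Delta^{1/4}E\mathbf\Omega$, where
$$E=\int dt\,dt'\,\overline{W_{nn'}(t,t')}\;J\Delta^{it'}D_{n',j'}\Delta^{-it'}J\otimes\Delta^{it}D_{n,j}\Delta^{-it}.$$
The spectrum of $\log\mathbf\Delta$ in $a$ lies within $8\pi$ of $2\pi(n+n')$. Call the associated operator $G_*=G(v^a)$. Lemma 3.1 yields

$$\begin{aligned}\|G_*\|_\infty&\lessapprox c_{nn'}\,e^{\pi(|n|+|n'|)/2}\,e^{m_\alpha(j+j')},\\ \|G_*\|_2&\lessapprox c_{nn'}\,e^{-\pi|n+n'|/2}\,e^{-(2-m_\alpha)(j+j')}.\end{aligned} \tag{4.3}$$

Let $X$ be the self-adjoint part of the sum of those $G_*$ with $|n|,|n'|\le r$ and $j+j'\le r/2$. The number of these terms is polynomial in $r$.

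To estimate them, use $\|G_*\|_q\le\|G_*\|_\infty^{1-2/q}\|G_*\|_2^{2/q}$ and $|n|+|n'|\le|n+n'|+|n-n'|$. For $q\le4$ the resulting coefficient of $|n+n'|$ is not positive, so
$$\|G_*\|_q\lessapprox c_{nn'}\,e^{(\pi/2-\pi/q)|n-n'|}\,e^{(m_\alpha-4/q)(j+j')}.$$
Take $\phi=\pi/2-\pi/q$ in (4.2). Since $4/q\ge1$ and $\sin(\pi/q)\ge1/2$, we find
$$\|G_*\|_q\lessapprox e^{-m_\alpha r\sin(\pi/q)+(m_\alpha-1)r/2}\le e^{-r\sin(\pi/q)}.$$

The remaining terms make up $Y_1$, and we estimate them by the second line of (4.3).

- For $|n|,|n'|\le r$ and $j+j'>r/2$, take $\phi=0$. The sum is $\lessapprox e^{-m_\alpha r-(2-m_\alpha)r/2}\le e^{-3r/2}$.
- For $\max(|n|,|n'|)>r$, take $\phi=\pi/4$ and use $|n+n'|+|n-n'|=2\max(|n|,|n'|)$. The sum is $\lessapprox e^{-\pi r/2}\le e^{-3r/2}$.

Under (B4), conjugation with $1\otimes V$ preserves $\mathcal R$, $d$ and $\tau$, and sends $X$ to $-X$. Hence $\tau(X^3)=0$. ∎

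## 5 The continuum

The continuum part $\delta_2$ has size $e^{-2r}$, the same as the term we want to compute. We therefore need an estimate that is better than one in norm. This is the only place where nuclearity enters.

**Proposition 5.1.** *Assume (B1)–(B3), and put $\lambda_p=3-p/(4-2p)$. For large $r$, the functional $\delta_2$ is normal, and $G(\delta_2)=Y_2+Z$ with self-adjoint operators such that*
$$\|Y_2\|_2\lesssim e^{-(\lambda_p-1)r},\qquad\|Z\|_1\lesssim e^{-\lambda_pr}.$$

*Proof.* We can take the $\lambda_i$ in (B3) decreasing, so that $\lambda_N\lesssim N^{-1/p}$. The tail $\sum_{i>N}\lambda_if_i(\cdot)\xi_i$ has nuclear norm $\lesssim N^{1-1/p}$.

This tail factors as the bounded map $B\mapsto(\lambda_i^{p/2}f_i(B))_{i>N}\in\ell^2$, followed by the operator $e_i\mapsto\lambda_i^{1-p/2}\xi_i$. The latter has Hilbert–Schmidt norm $\lesssim N^{1-1/p}$, so its $N$-th singular value is $\lesssim N^{1/2-1/p}$. Let $\Pi_N$ project onto the orthogonal complement of $\xi_1,\dots,\xi_N$ and of its first $N$ singular vectors in $\mathcal H$. Then
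$$\|\Pi_N\Xi\|\lesssim N^{1/2-1/p},\qquad\|\Pi_N\Xi\|_{\rm nuc}\lesssim N^{1-1/p}.$$

For $r>2s$ we have $\delta_2(A\otimes B)=\langle\Xi(JAJ),T\,\Xi(B)\rangle$. Here $T$ is the part of $e^{-(r-2s)H}$ with mass $\ge2$, so $\|T\|\lesssim e^{-2r}$. We split $T$ into two parts.

- The operator $T-\Pi_NT\Pi_N$ has rank at most $4N$. It contributes a functional $v^a$ with $\|a\|\lesssim e^{-2r}N^{1/2}$.
- The operator $\Pi_NT\Pi_N$ contributes a series of product functionals whose norms sum to $\lesssim e^{-2r}N^{3/2-2/p}$.

Thus $\delta_2$ is a norm limit of normal functionals on the algebraic tensor product. It therefore extends to a normal functional, and the bounds persist by Kaplansky's density theorem. Lemma 3.1 gives, for all $N\ge1$,
$$\mu_t(G(\delta_2))\lesssim e^{-2r}\big(N^{1/2}t^{-1/2}+N^{3/2-2/p}\,t^{-1}\big).$$
Also $\|\delta_2\|\lesssim e^{-2r}$, so $\mu_t(G(\delta_2))\lesssim e^{-2r}/t$. We use the latter bound for $t\ge1$, and optimize the former in $N$ for $t<1$. The result is
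$$\mu_t(G(\delta_2))\lesssim e^{-2r}\,t^{-\vartheta}\quad(t>0),\qquad\vartheta:=\frac{4-p}{8-4p}\in\big(\tfrac12,\tfrac34\big].$$

Put $t_0=e^{-2r}$. Let $Z$ be the spectral part of $G(\delta_2)$ where its modulus exceeds $\mu_{t_0}(G(\delta_2))$, and let $Y_2$ be the rest. Then
$$\|Z\|_1\lesssim e^{-2r}t_0^{1-\vartheta},\qquad\|Y_2\|_2\lesssim e^{-2r}t_0^{1/2-\vartheta}.$$
Since $4-2\vartheta=\lambda_p$, these are the stated bounds. ∎

We can now collect the results.

*Proof of Theorem 2.2.* By (2.2) and Props. 4.2 and 5.1, $\omega_r$ is a normal state for large $r$, and
$$G(\omega_r-\sigma)=X+(Y_1+Y_2)+Z.$$
Apply Lemma 3.3 with $q=3$, or with $q=4$ under (B4). Since $2<\lambda_p<3$, we have
$$\eta\lessapprox e^{-qr\sin(\pi/q)}+e^{-\lambda_pr}.$$
Note that $q\sin(\pi/q)$ equals $3\sqrt3/2$ for $q=3$ and $2\sqrt2$ for $q=4$. The logarithm in Lemma 3.3 costs one more power of $r$. Finally, (4.1) gives $\|G(\delta_1)\|_2\lesssim e^{-r}$, so
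$$\tfrac12\|X+Y_1+Y_2\|_2^2=\tfrac12\|G(\delta_1)+Y_2\|_2^2=\tfrac18\sum_\alpha K_0(2m_\alpha r)+O(e^{-\lambda_pr}).$$
∎

## 6 The Ising model

We recall the model from [Lec05]. The space $\mathcal H$ is the antisymmetric Fock space over $L^2(\mathbb R)$, with creators $z^\dagger$, annihilators $z$, and parity $V$. The algebra $\mathcal M$ is generated by the fields $\varphi(f)=z^\dagger(f)+z(f)$, where $f$ runs through the real subspace $\mathcal K$ of one-particle vectors localized in $\mathcal W$. The commutant is generated by $\varphi'(g)=(z^\dagger(g)-z(g))V$, with $g$ in the symplectic complement $\mathcal K'$.

The computation below uses the resolvent representation familiar from free fermions [CH09, LX18].

*Proof of Theorem 2.3.* Choose even-dimensional subspaces of $\mathcal K'$ and $\mathcal K$. By monotonicity, $I(r)$ is at least the mutual information of the matrix algebras that they generate.

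Let $V_L$ be the parity operator of the left matrix algebra. The elements $i\varphi'(g)V_L\otimes1$ and $V_L\otimes\varphi(f)$ generate the tensor product as a Clifford algebra. In $\omega_r$, monomials in these generators have the same expectation values as the corresponding monomials in $\varphi(ig)=i\varphi'(g)V$ and $-\varphi(U(0,r)f)$ have in the Fock vacuum. For even degree, this is seen by cancelling the factors $V_L$ and moving the factors $V$ onto $\Omega$. For odd degree, both sides vanish.

So $\omega_r$ restricts to a quasifree state. Its two-point operator $C$ is a compression of
$$\begin{pmatrix}(1+e^{-2\pi\nu})^{-1}&R\\R^*&(1+e^{2\pi\nu})^{-1}\end{pmatrix},\qquad R=(2\cosh\pi\nu)^{-1/2}e^{-rH}(2\cosh\pi\nu)^{-1/2},$$
up to a constant phase in $R$. Here we use (2.1), and identify a right field $X$ with $(1+\Delta)^{1/2}X\Omega$ and a left field with $(1+\Delta^{-1})^{1/2}X\Omega$. The product state has the diagonal part $C_0$ of $C$ as its two-point operator.

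The mutual information of the matrix algebras is therefore
$$\operatorname{Tr}C\log C-\operatorname{Tr}C_0\log C_0=-\int_0^\infty du\,\log\det(1-A_u^*A_u).$$
Here $A_u$ is the off-diagonal block of $(C_0+u)^{-1/2}C(C_0+u)^{-1/2}$. The integrand $-\log\det(1-A_u^*A_u)$ is at least $\|A_u\|_{\rm HS}^2+\frac12\|A_u\|^4$.

Now let the subspaces increase to dense ones, and substitute $u=(e^{2\pi b}-1)^{-1}$. The operators $A_u$ converge strongly, up to the phase, to
$$A(b)=\sinh(\pi b)\,\cosh^{-1/2}(\pi(\nu+b))\;e^{-rH}\cosh^{-1/2}(\pi(\nu-b)).$$
Both norms are lower semicontinuous, so Fatou's lemma gives

$$I(r)\ge\int_0^\infty\frac{\pi\,db}{2\sinh^2\pi b}\Big(\|A(b)\|_{\rm HS}^2+\tfrac12\|A(b)\|^4\Big). \tag{6.1}$$

With $k$ as in Sec. 4.2, the first term is
$$\frac\pi4\int_{\mathbb R^3}\frac{|k(\nu'-\nu)|^2\,db\,d\nu\,d\nu'}{\cosh\pi(\nu'+b)\,\cosh\pi(\nu-b)}=\frac\pi8\int|k(y)|^2dy=\frac18K_0(2r).$$

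For the second term we use the saddle point asymptotics
$$K_{iy}(r)\sim\sqrt{\pi/2}\,(r^2-y^2)^{-1/4}\exp\big(-\sqrt{r^2-y^2}-y\arcsin(y/r)\big),$$
valid uniformly for $y/r$ in compact subsets of $(0,1)$. For $|y-r/\sqrt2|\le2$ and large $r$, it gives $k(y)\gtrsim r^{-1/2}e^{-(1+\pi/4)r/\sqrt2}$.

Let $|2b-r/\sqrt2|\le1$. Testing $A(b)$ on the indicator functions of unit intervals centred at $\nu'=-b$ and $\nu=b$, we obtain
$$\|A(b)\|\gtrsim e^{\pi b}\,r^{-1/2}\,e^{-(1+\pi/4)r/\sqrt2}.$$
This range of $b$ contributes to the second term of (6.1) at least a constant times
$$e^{\pi r/\sqrt2}\,r^{-2}\,e^{-(4+\pi)r/\sqrt2}=r^{-2}e^{-2\sqrt2\,r}.$$
∎

## 7 Chiral conformal nets

The tools of Sec. 3 also settle the conformal counterpart of (1.1), predicted in [CCT11]. Consider a local Möbius covariant net on the circle with $\operatorname{Tr}e^{-\beta L_0}<\infty$ for some $\beta$. Let $h$ be the lowest positive eigenvalue of $L_0$, and $N_h$ its multiplicity.

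**Theorem 7.1.** *The vacuum mutual information of two disjoint intervals with cross ratio $x\to0$ is*
$$N_h\,\frac{\sqrt\pi}{4}\,\frac{\Gamma(2h+1)}{\Gamma(2h+3/2)}\Big(\frac x4\Big)^{2h}(1+o(1)).$$

*Proof.* Let $\mathcal M$ be the algebra of the upper semicircle. By covariance, we can take the two intervals to be the lower semicircle and the image of the upper one under the symmetric contraction by $e^{-\ell}$. Then $x=4e^{-\ell}/(1+e^{-\ell})^2$.

By [BDL07], conjugating this contraction with $\Delta^{1/4}$ gives $e^{-\ell L_0}$. The joint state on $\mathcal M'\,\bar\otimes\,\mathcal M$ is therefore $\sigma+v_T$, where $T$ is the part of $e^{-\ell L_0}$ on $\Omega^\perp$. As $\ell\to\infty$, $e^{h\ell}T$ converges in Hilbert–Schmidt norm to the eigenprojection $P_h$. By Lemma 3.1(iii), $e^{h\ell}G(v_T)\to G(v_{P_h})$ in $L^2$.

For fixed $t<1$, we have $1+tG\ge1-t$. Hence, in the notation of Prop. 3.2, $e^{2h\ell}\gamma_t\to\|G(v_{P_h})\|_2^2$. Moreover $d_t\ge(1-t)d$, so (3.2) and a shift of $y$ in (3.1) give $(1-t)\gamma_t\le\gamma_0$. By dominated convergence, the mutual information is $\frac12e^{-2h\ell}\|G(v_{P_h})\|_2^2\,(1+o(1))$.

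Vectors in the range of $P_h$ are lowest weight vectors, so $P_h\Delta^{it}P_h=\cosh^{-2h}(\pi t)P_h$. Also, $w(x)=\frac\pi2\int e^{itx}\cosh^{-2}(\pi t)\,dt$. It follows that
$$\|G(v_{P_h})\|_2^2=N_h\,\frac\pi2\int\frac{dt}{\cosh^{4h+2}\pi t}=N_h\,\frac{\sqrt\pi}2\,\frac{\Gamma(2h+1)}{\Gamma(2h+3/2)}.$$
Since $e^{-\ell}\sim x/4$, this proves the claim. ∎

## 8 Conclusions and outlook

The Bessel terms in (1.1) hold in every massive two-dimensional theory satisfying (B1)–(B3). They are independent of the interaction because the second order term of relative entropy depends only on the action of boosts and translations on the one-particle coefficients.

The higher orders are not ordered by particle number in the way (1.1) suggests. The $q$-th order can be dominated by modular frequencies proportional to $r$, where it decays like $e^{-q\sin(\pi/q)mr}$ rather than $e^{-qmr}$. For $q=4$ this effect is present in the Ising model.

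Some questions remain. Without a parity symmetry, our exponent is $3\sqrt3/2$ at best, and we do not know whether a cubic coupling can produce a term of that size. A finer estimate of $\tau(X^3)$ would decide this. We have not shown that the coefficient of the $e^{-2\sqrt2\,mr}$ term is independent of the interaction, although its origin in the one-particle kernel suggests so. Finally, our results concern the mutual information of the continuum theory. Convergence of lattice entropy differences to $I(r)$ is a separate problem.
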